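\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\Bh}{\mathcal{B}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Th}{\mathcal{T}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\eo}{\mathfrak{o}}
\newcommand{\eC}{\mathfrak{C}}
\newcommand{\eX}{\mathfrak{X}}
\newcommand{\eZ}{\mathfrak{Z}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oX}{\overline{X}}
\newcommand{\ox}{\overline{x}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Gal}{\mathrm{Gal}}
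\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\silo}{\stackrel{\sim}{\longrightarrow}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\mbox{}\hfill$\Box$\medskip}
\begin{document}
\title{Connections on $p$-adic curves and $B_{\dR}$-representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Monodromy identifies the vector bundles with connection on a compact Riemann surface with the complex representations of its fundamental group. Weil determined which bundles occur: those whose indecomposable summands all have degree zero \cite{We}.

We prove $p$-adic counterparts of both statements.

Our starting point is the paper \cite{DW1} of Deninger and Werner. They attach a $\C_p$-representation of the fundamental group to each bundle on a $p$-adic curve which becomes trivial modulo every power of $p$ on suitable coverings. In \S\,7 they ask whether all bundles in Weil's class can be reached, whether the theory has a refinement over Fontaine's field $B_{\dR}$, and whether Gauss--Manin bundles go to \'etale cohomology. Their functor cannot reach Weil's class, since its objects are semistable \cite{DW2}. We show that all three questions have positive answers once the bundle is given a connection and the coefficients are taken in $B_{\dR}$. No hypothesis on $p$, on the rank, or on the reduction of the curve or the bundle is needed.

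To be precise, let $X$ be a smooth projective geometrically connected curve over a finite extension $K$ of $\Q_p$, and let $x\in X(K)$. The group $G_K=\Gal(\oK/K)$ acts on $\pi_1(\oX,\ox)$ and on $B_{\dR}$. To \emph{every} vector bundle with connection $(E,\nabla)$ on $X$ we attach a continuous $G_K$-equivariant representation of $\pi_1(\oX,\ox)$ on $E_x\otimes_KB_{\dR}$. The main result, theorem \ref{main}, says that this is an equivalence of tensor categories. In particular there is a bijection
\begin{equation}\label{bij}
\{(E,\nabla)\text{ of rank $r$ with a basis of }E_x\}/\!\cong\ \silo\ \Hom_{\mathrm{cont},G_K}\big(\pi_1(\oX,\ox),\GL_r(B_{\dR})\big).
\end{equation}
This is a non-abelian form of the comparison $H^1_{\dR}(X)=(H^1(\oX,\Q_p)\otimes B_{\dR})^{G_K}$. It is also a higher rank analogue of the description of the $K$-points of an abelian variety by equivariant characters in \cite{DW1}, \S\,2.

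It follows that the bundles coming from equivariant representations are exactly those of Weil's class, and that the Zariski closure of the $p$-adic monodromy is the differential Galois group. If $E$ lies in the category of Deninger and Werner, their representation is ours modulo the period $t$.

We treat open curves as well. There we obtain a fully faithful functor on all connections with regular singularities, and the monodromy around a puncture is $\exp(t\,\mathrm{Res}\,\nabla)$ for semistable logarithmic connections of degree zero.

Liu and Zhu \cite{LZ} and Diao, Lan, Liu and Zhu \cite{DLLZ} pass from $p$-adic local systems to connections. In the opposite direction, Scholze \cite{Sch2} attaches to a filtered connection a locally free module over the sheaf $\BB^+_{\dR}$. Such a module is in general not induced by a representation, and our task is to show that it is for a suitable filtration. Representations were previously available for unipotent connections and certain connections of crystalline origin (see \cite{Ol}), and for those in a periodic Higgs--de Rham flow \cite{LSZ}.

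Modulo $t$, our task is a case of Faltings' question whether semistable Higgs bundles of degree zero come from representations under the $p$-adic Simpson correspondence \cite{Fa}, \cite{He}. Xu \cite{Xu} translated that question into one on potentially strongly semistable reduction. Xu and Zhu \cite{XZ} recently settled the case of rank two with non-zero nilpotent Higgs field, for a lifting of the curve that is allowed to depend on the bundle. Here the rank is arbitrary, the lifting is the canonical one, and logarithmic poles are allowed.

Our methods have limits. We consider only curves, and only connections defined over a finite extension of $\Q_p$. For open curves we do not determine the essential image.

The paper is arranged as follows. Section 2 attaches to a filtered connection a module $\MM_{\Fil}$ on the limit of all finite covers of $X$, with reduction $\Vh$ modulo $t$. The filtration will be Simpson's \cite{Si}.

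In section 3 we approximate Galois invariant norms on $\Vh$ at the $n$-th level of a toric tower, with an error $O(p^{-n})$ that does not depend on the norm. The method is that of Tate and Sen \cite{Ta}, \cite{Sen}. For scalars, estimates of this shape are due to Le Borgne \cite{LB}.

In section 4 we use semistability to find an invariant norm whose reduction is as close to negative as we wish. The argument is modelled on Langton's \cite{Lt}.

Section 5 combines the two. Up to a small error, the Frobenius twists of the reduction descend to one fixed curve over a finite ring, where they belong to a fixed finite set. Two of them then agree, and this trivializes $\Vh$. The use of Frobenius periodicity goes back to Lange and Stuhler \cite{LS} and is central to \cite{DW2} and \cite{LSZ}.

Section 6 contains the main theorem and its consequences, and section 7 some open questions.

\section{Connections and their period sheaves}

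We normalize valuations by $v(p)=1$ and choose compatible powers $p^a\in\oK$ for $a\in\Q$. We write $\eo=\eo_{\C_p}$, $B^+=B^+_{\dR}$ and $B=B^+[1/t]$, where $t=\log[\varepsilon]$. The cyclotomic character is $\chi$.

Let $X/K$ be as above, let $D\subset X$ be a reduced divisor, possibly empty, and put $U=X\setminus D$. Fix an algebraic closure $\Omega\supset\oK$ of $K(X)$ and set $G=\Gal(\Omega/K(X))$. A \emph{model} is a normal projective flat $\eo_K$-scheme $\eX$ whose function field is a finite extension of $K(X)$ in $\Omega$. Its normalization in $\Omega$ is denoted by $\eX^+$. On the special fibre of $\eX^+$ we have the sheaves
\[
\Oh^+=\varprojlim\Oh_{\eX^+}/p^n\qquad\text{and}\qquad\hO=\Oh^+[1/p].
\]
A \emph{generic point} will mean a generic point $\xi$ of this special fibre. It defines a valuation on $\Omega$, with completion $C_\xi$.

\begin{lemma}\label{basic}
Let $\eX$ be a model and $a>0$ rational.\\
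{\bf a} A local section of $\hO$ lies in $\Oh^+$ if it is integral at all generic points.\\
{\bf b} For $a\le1$, Frobenius is an isomorphism $\Oh^+/p^{a/p}\to\Oh^+/p^a$.\\
{\bf c} We have $H^0(\Oh^+/p^a)=\eo/p^a$ and $H^1(\Oh^+/p^a)=0$. For an ample line bundle $L$ on $\eX^+$ we have $H^0(L^{-1}/p^a)=0$.\\
{\bf d} If $\eX$ is regular, then $\eX^+\to\eX$ is faithfully flat. Moreover, a section of $\Oh^+$ over an affine open of $\eX$ which is invariant modulo $p^{n+2}$ under $\Gal(\Omega/K(\eX))$ lies in $\Oh_\eX+p^n\Oh^+$.
\end{lemma}

\begin{proof}
Parts {\bf a} and {\bf b} follow from normality and the existence of $p$-th roots.

{\bf c} A section is defined on some model. By {\bf a} it is determined by its pullback to a semistable model dominating that one, and there the assertions on $H^0$ are clear. By \cite{Bh}, Theorem 3.1, the higher cohomology of $\Oh/p$ on a proper flat $\eo_K$-scheme is killed by a finite surjective cover. This gives $H^1=0$ for $a=1$. The general case follows by d\'evissage, since $H^2$ vanishes on a curve.

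{\bf d} Normal surfaces are Cohen--Macaulay, which gives flatness. Ax \cite{Ax} proved that an element whose conjugates over a complete field are congruent modulo $p^c$ is congruent to an element of that field modulo $p^{c-p/(p-1)^2}$. So the class of our section in $(\Oh_{\eX^+}/\Oh_\eX)/p^n$ vanishes at the generic points. As $\Oh_{\eX^+}/\Oh_\eX$ is flat over $\Oh_\eX$, this class is zero.
\end{proof}

The rings of sections of $\hO$ over affine opens are perfectoid. Their adic spectra glue to a perfectoid space $\tX$ with an action of $G$. It is the limit of all finite normal covers of $X$ and does not depend on $\eX$. Let $\BB^+$ be the sheaf $\BB^+_{\dR}$ on $\tX$, see \cite{Sch2}, \S\,6. It is $t$-torsion free and $t$-adically complete, with $\BB^+/t=\hO$. Lemma \ref{basic}\,{\bf c} gives
\begin{equation}\label{coh}
H^0(\tX,\hO)=\C_p,\qquad H^1(\tX,\hO)=0,\qquad H^0(\tX,\BB^+)=B^+.
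\end{equation}

Let $E$ be a vector bundle of rank $r$ on $X$ with a connection $\nabla:E\to E\otimes\Omega^1_X(\log D)$. A \emph{coordinate} on an open subset of $X$ is an \'etale map $T$ to the affine line whose zero locus is the part of $D$ in that subset. Put $\nabla_T=\nabla(T\,d/dT)$. A system $T^\flat$ of $p$-power roots of $T$ in $\Omega$ determines a unique $K$-algebra map $s:\Oh_X\to\BB^+$ over the open subset which lifts the inclusion into $\hO$ and sends $T$ to $[T^\flat]$.

If $s'$ comes from another choice, then $s'(T)=u\,s(T)$ for a canonical $u\in1+t\BB^+$. Taylor's formula
\begin{equation}\label{taylor}
s'^*e\longmapsto\sum_{n\ge0}\frac{(\log u)^n}{n!}\,s^*(\nabla_T^ne)
\end{equation}
identifies $s'^*E$ with $s^*E$. So the $s^*E$ glue to a locally free $G$-equivariant $\BB^+$-module $\MM=\MM(E)$ with $\MM/t=E\otimes\hO$. It is the value of the logarithmic crystal defined by $E$ on the thickening $\BB^+$, cf.\ \cite{Ka}, \S\,6. Hence it is exact in $E$ and compatible with tensor products and with pullback along finite maps of curves. For $D=\emptyset$ it is the pullback to $\tX$ of the sheaf $(E\otimes\Oh\BB^+_{\dR})^{\nabla=0}$ of \cite{Sch2}, \S\,7. If $gT^\flat=\varepsilon^{c(g)}T^\flat$, then
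\begin{equation}\label{actM}
g(s^*e)=\sum_{n\ge 0}\frac{(c(g)t)^n}{n!}\,s^*(\nabla_T^ne)\qquad\text{for }g\in G.
\end{equation}

Now let $\Fil^\bullet$ be a finite decreasing filtration of $E$ by subbundles which satisfies Griffiths transversality. Let $(\gr E,\theta)$ be the associated logarithmic Higgs bundle. Formula (\ref{taylor}) respects
\[
\MM_{\Fil}=\sum_it^{-i}s^*\Fil^i\subset\MM[1/t],\qquad\text{and we set}\qquad\Vh=\MM_{\Fil}/t\MM_{\Fil}.
\]
Locally $\Vh=W\otimes\hO$ with $W=\bigoplus_it^{-i}\gr^iE$. Let $\theta_T$ be the nilpotent endomorphism of $W$ induced by $t\nabla_T$. Then $g\in G$ acts on the $i$-th summand of $W$ by
\begin{equation}\label{actW}
\chi(g)^{-i}\exp(c(g)\theta_T).
\end{equation}
The transition maps of $\Vh$ are exponentials of multiples of $\theta_T$. So if $H_k$ denotes the kernel of the Higgs field on $\bigwedge^k\gr E$, then $H_k\otimes\hO$ is globally a subbundle of $\bigwedge^k\Vh$. In particular $\det\Vh\cong\det E\otimes\hO$.

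In sections 3 to 5 we assume that {\it $(\gr E,\theta)$ is semistable of degree zero}, and we prove that $\Vh$ is a trivial bundle. For this purpose $K$ may be enlarged.

\section{Invariant metrics and their approximation at finite level}

After enlarging $K$, there is an $n_0\ge2$ such that $\mu_{p^{n_0}}\subset K$ and $K_n=K(\mu_{p^{n_0+n}})$ is totally ramified of degree $p^n$ over $K$ for all $n$. Let $\pi_n$ be a uniformizer of $K_n$. We may also assume that $X$ has a regular model $\eX$ whose special fibre is reduced with strict normal crossings, and on which $D$ extends to a disjoint union of sections.

Cover the special fibre by finitely many \emph{charts} $\Spec A$, where $A$ is \'etale over one of
\[
\eo_K[T^{\pm1}],\qquad\eo_K[T],\qquad\eo_K[T,\pi_0/T],
\]
and $T$ is a coordinate on the generic fibre. Let $A_n$ be the base change of $A$ to
\[
\eo_{K_n}[T^{\pm1/p^n}],\qquad\eo_{K_n}[T^{1/p^n}],\qquad\eo_{K_n}[T^{1/p^n},\pi_n/T^{1/p^n}]
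\]
respectively. Then $A_n$ is \emph{regular} and finite over $A$. Its special fibre is reduced and maps homeomorphically onto that of $A$.

Fix a generic point $\xi$ over the chart. Let $F_n\subset C_\xi$ be the closure of the fraction field of $A_n$, and put $F=F_0$ and $F_\infty=\bigcup F_n$. The field $F_n$ has uniformizer $\pi_n$ and is Galois of degree $p^{2n}$ over $F$, with purely inseparable residue extension. The pro-$p$ group $\Gamma=\Gal(F_\infty/F)$ has topological generators $\gamma,\sigma$ with
\[
c(\gamma)=\chi(\gamma)=1,\qquad c(\sigma)=0,\qquad\chi(\sigma)=1+p^{n_0}.
\]
The subgroup fixing $F_j$ is generated by $\gamma^{p^j}$ and $\sigma^{p^j}$.

For explicit estimates we pass to a subfield. Let $K^\circ_n=\Q_p(\mu_{p^{n_0+n}})$, let $F^\circ$ be the closure of $K^\circ_0(T)$ in $F$, and put $F^\circ_n=F^\circ K_n^\circ(T^{1/p^n})$. Then $F/F^\circ$ is finite, and $F_n=F\otimes_{F^\circ}F^\circ_n$ by comparison of degrees. The valuation on $K^\circ_n(T^{1/p^n})$ is a Gauss valuation, so there is an isometry
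\begin{equation}\label{dec}
\widehat F^\circ_\infty=\widehat{\bigoplus}_{\alpha\in\Z[1/p]\cap[0,1)}\big(F^\circ\widehat\otimes_{K_0^\circ}\widehat K^\circ_\infty\big)\,T^\alpha .
\end{equation}

\begin{lemma}\label{tate}
The normalized traces extend to $\Gamma$-equivariant $F_n^\circ$-linear projections $\tau_n:\widehat F^\circ_\infty\to F^\circ_n$ with $v(\tau_ny)\ge v(y)-O(p^{-n})$. For fixed $j$, large $n$ and $y\in\ker\tau_n$ we have
\[
v(y)\ge\min\big(v(\gamma^{p^j}y-y),\,v(\sigma^{p^j}y-y)\big)-O(p^{-n}).
\]
\end{lemma}

\begin{proof}
We have $\tau_n=\tau'_n\tau''_n$, where $\tau_n'$ kills the summands of (\ref{dec}) with $p^n\alpha\notin\Z$, and $\tau''_n$ is the normalized trace to $K^\circ_n$. The latter preserves integrality, so it lowers valuations by $O(p^{-n})$ at most. On each summand killed by $\tau'_n$, the element $\gamma^{p^j}$ acts by a root of unity of order greater than $p^{n-j}$. It remains to show that $\sigma'=\sigma^{p^j}$ has the property that $\sigma'-1$ is invertible on $\ker\tau_n''\subset\widehat K^\circ_\infty$, with an inverse lowering valuations by $O(p^{-n})$.

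Let $m>n$ and let $\zeta$ be a primitive $p^{n_0+m}$-th root of unity. The image of $\tau''_m-\tau''_{m-1}$ is $\bigoplus_{0<i<p}K^\circ_{m-1}\zeta^i$, and the projections to these summands lower valuations by $O(p^{-m})$. The root of unity $\zeta'=\sigma'\zeta/\zeta$ has order $p^{m-j}$. Put $d=v(\zeta'-1)=O(p^{-m})$. Using the uniformizer $\zeta^p-1$, we find for non-zero $y\in K^\circ_{m-1}$ that
\[
v(\sigma'y-y)\ge v(y)+pd-v(\zeta^p-1)>v(y)+d.
\]
Hence $(\sigma'-1)(y\zeta^i)=(\zeta'^i\sigma'y-y)\zeta^i$ has valuation exactly $v(y)+d$. Summing the inverses over $m>n$ proves the claim.
\end{proof}

\begin{lemma}\label{unip}
Let $W$ be a continuous $F$-linear representation of $\Gamma$ of dimension at most $p^j$, and let $\Lambda_n\subset W\otimes F_n$ be a $\Gamma$-stable $\eo_{F_n}$-lattice. Then $\Gal(F_\infty/F_{j+i})$ acts trivially on $\Lambda_n/(p,\pi_n^{p^i})\Lambda_n$ for all $i\ge0$. The same holds over $F^\circ$, with a uniformizer of $F_n^\circ$.
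\end{lemma}

\begin{proof}
An element $g\in\Gamma$ acts on $\pi_n^l\Lambda_n/\pi_n^{l+1}\Lambda_n$ linearly over the residue field and with $p$-power order. So it acts unipotently, and $g^{p^j}-1$ maps $\pi_n^l\Lambda_n$ into $\pi_n^{l+1}\Lambda_n$ for every $l$. Now use $g^{p^{j+i}}-1\equiv(g^{p^j}-1)^{p^i}$ modulo $p$.
\end{proof}

We write norms additively, so that the unit ball of a norm $\nu$ is $\{\nu\ge0\}$. The point of the next result is that its constants do not depend on $\nu$.

\begin{prop}\label{local}
Let $W$ be an $F$-linear representation of $\Gamma$ which is continuous and triangular, with powers of $\chi$ on the diagonal. There is a constant $c$ with the following property for all large $n$. If $\Lambda$ is the unit ball of a $\Gal(\overline F/F)$-invariant norm on $W\otimes C_\xi$, then the $\eo_{C_\xi}$-span of $\Lambda_n=\Lambda\cap(W\otimes F_n)$ contains $p^{c/p^n}\Lambda$.
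\end{prop}

\begin{proof}
The field $\widehat F_\infty$ is perfectoid. So for a finite Galois extension $F'/F_\infty$ and $\delta>0$ there are $a_i,b_i\in\eo_{F'}$ with $p^\delta y=\sum a_i\mathrm{Tr}(b_iy)$ on $F'$, up to a unit. Hence $\Lambda\cap(W\otimes\widehat F_\infty)$ generates $\Lambda$ up to $p^\delta$, and we may work in $W\otimes\widehat F_\infty$. By restriction of scalars we may replace $F$ by $F^\circ$. We now use induction on $\dim W$.

Let $W'\subset W$ be a stable subspace of codimension one and $\Lambda'=\Lambda\cap(W'\otimes\widehat F_\infty)$. By induction, coordinates in a basis of $\Lambda'_n$ compute the norm on $W'\otimes\widehat F_\infty$ up to $O(p^{-n})$. Choose $y\in\Lambda$ whose image $\overline y$ lies in $(W/W')\otimes F_n$ and generates the image of $\Lambda$ up to $p^{O(p^{-n})}$. For $g\in\Gamma$ we have $g\overline y=u_g\overline y$ with a principal unit $u_g$ of $F_n$, and therefore $gy-u_gy\in\Lambda'$.

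For $N\ge n$ put $z=(1-\tau_N)y\in W'\otimes\widehat F_\infty$. Then $gz-u_gz=(1-\tau_N)(gy-u_gy)$. Let $\mathbf z$ be the coordinate vector of $z$ and $U_g$ the matrix of $g$ on $\Lambda'_n$. We obtain
\[
\tau_N\mathbf z=0,\qquad v(U_g\,g(\mathbf z)-u_g\mathbf z)\ge-O(p^{-n}).
\]
Fix $j$ with $p^j\ge\dim W$ and take $g=\gamma^{p^j}$ or $\sigma^{p^j}$. By lemma \ref{unip}, $U_g$ is congruent to $1$ modulo the maximal ideal. Thus
\[
v(g\mathbf z-\mathbf z)\ge\min\big(-O(p^{-n}),\,v(\mathbf z)+v(\pi_n)\big).
\]
Take $N=n+l$, with a constant $l$ so large that the error in lemma \ref{tate} at level $N$ is less than $v(\pi_n)$. Then that lemma gives $v(\mathbf z)\ge-O(p^{-n})$.

So $\tau_Ny=y-z$ is defined over $F_N$, lifts $\overline y$ and has norm at least $-O(p^{-n})$. A multiple of it by a scalar of valuation $O(p^{-n})$ lies in $\Lambda_N$. Together with $\Lambda_n'$, this multiple generates $\Lambda$ up to $p^{O(p^{-N})}$.
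\end{proof}

A \emph{metric} on $\Vh$ is a $G$-invariant family $\nu=(\nu_\xi)$ of norms on the fibres of $\Vh$ at the generic points of $\eX^+$. Metrics exist, because the generic points form finitely many orbits and $\Gamma$ is compact. Let $\Lambda(\nu)\subset\Vh$ be the sheaf on $\eX^+$ of sections $y$ with $\nu_\xi(y)\ge0$ for all $\xi$. For a basis $w$ of $\Vh$ and a ring $R$ we write $wR$ for the $R$-span of $w$. Fix $j_0$ with $p^{j_0}\ge r$.

\begin{prop}\label{global}
There are integers $b$ and $N_0$ with the following property. For every metric $\nu$ and $N\ge N_0$, locally on each chart, $\Vh$ has a basis $w$ such that:\\
{\bf a} $w\Oh^+\subset\Lambda(\nu)\subset\pi_N^{-b}w\Oh^+$.\\
{\bf b} If $g\in G$ fixes $A_{j_0+i}$, then $gw\equiv w$ modulo $(p,\pi_N^{p^i})\,w\Oh^+$.
\end{prop}

\begin{proof}
Consider the elements of $W\otimes_AA_N$ with $\nu_\xi\ge0$ for all $\xi$. The points $\xi$ above one component of the special fibre are conjugate under the group fixing $\bigcup A_n$, which acts trivially on $W\otimes A_N$ by (\ref{actW}). So these elements form a finitely generated reflexive $A_N$-module, whose completions at the components are the lattices $\Lambda_N$ of proposition \ref{local}. Since $A_N$ is regular of dimension two, the module is projective. Let $w$ be a local basis. At the generic points, {\bf a} is proposition \ref{local} and {\bf b} is lemma \ref{unip}. By lemma \ref{basic}\,{\bf a} this suffices.
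\end{proof}

We call such a $w$ a \emph{basis of level $N$} for $\nu$.

\section{Metrics with almost negative reduction}

Fix a very ample line bundle $L$ on $\eX$ whose degree on $X$ is at least twice the genus. Extracting roots of local equations defines $G$-equivariant line bundles $L^a$ on $\eX^+$ for all $a\in\Q$. For $a\ge0$ they are generated by global sections.

Call an $\Oh^+$-module $\Nh$ \emph{separated} if a local section $y$ vanishes as soon as the germs of $p^\delta y$ vanish at all generic points for all $\delta>0$. For example, $\Vh/\Lambda(\nu)$ is separated. Call $\Nh$ \emph{$a$-negative} if it is separated and $\Hom(L^a,\Nh)=0$. Both properties pass to submodules, products and extensions.

Call $\Th$ \emph{$a$-positive} if it has no non-zero map to an $a$-negative module. If $\Th$ is $a$-positive and $\Nh$ is $(a+a')$-negative, then $\mathcal Hom(\Th,\Nh)$ is $a'$-negative. Hence the tensor product of an $a$-positive and an $a'$-positive module is $(a+a')$-positive.

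\begin{theorem}\label{neg}
For every rational $a>0$ there is a metric $\nu$ such that $\Vh/\Lambda(\nu)$ is $a$-negative.
\end{theorem}

\begin{proof}
Start with any metric $\nu_0$ and put $\Lambda_0=\Lambda(\nu_0)$. For $R\ge1$ let $\Lambda_R$ be the smallest submodule of $p^{-R}\Lambda_0$ which contains $\Lambda_0$ and for which $p^{-R}\Lambda_0/\Lambda_R$ is $a$-negative. It is $G$-stable. By minimality $\Lambda_R/\Lambda_0$ is $a$-positive, and so $\Lambda_R\subset\Lambda_{R+1}$.

The spans of the stalks of $\Lambda_R$ in the fibres at the generic points define a metric $\nu_R$. If $\nu_{R,\xi}(y)\ge0$, then approximating coefficients by germs of $\Oh^+$ shows that the germ of $p^\delta y$ lies in $\Lambda_R$ for all $\delta>0$. Since $\Vh/\Lambda_R$ is separated, it follows that $\Lambda_R=\Lambda(\nu_R)$.

Suppose that $\Lambda_R\subset p^{1-R}\Lambda_0$ for some $R$. A non-zero map $L^a\to\Vh/\Lambda_R$ would have a non-zero multiple killed by $p$, and this multiple would take values in $p^{-R}\Lambda_0/\Lambda_R$. So $\nu_R$ is as required. We now assume that there is no such $R$ and derive a contradiction. Below, $O(1)$ means bounded independently of $R$.

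\smallskip
{\it The limit subspaces.} Let $\lambda_1(R,\xi)\ge\dots\ge\lambda_r(R,\xi)\ge0$ be the elementary divisors of $\nu_R$ relative to $\nu_0$ at $\xi$, cf.\ \cite{BE}. Thus
\[
\lambda_1+\dots+\lambda_k=\sup\{-\nu_0(y_1\wedge\dots\wedge y_k):\nu_R(y_i)\ge0\}.
\]
The increasing limit of the $\nu_{R,\xi}$ is a seminorm. Let $S_\xi$ be its kernel and $k_\xi=\dim S_\xi$. Then $\lambda_i(R,\xi)\to\infty$ for $i\le k_\xi$. All norms on the quotient by $S_\xi$ are equivalent, so the unit ball of $\nu_{R,\xi}$ lies in $S_\xi+p^{-O(1)}\Lambda_0$.

We claim that $\bigwedge^kS_\xi\subset H_k\otimes C_\xi$ for $k=k_\xi$. This line is stable under the decomposition group. Choose a generator $y$ such that one coordinate of its highest non-zero graded component is $1$. By (\ref{actW}), $y$ is fixed by the kernel of $\chi$. So it is defined over $\widehat F_\infty$ and fixed by $\gamma$. Expand $y=\sum y_\alpha T^\alpha$ using (\ref{dec}). On the $\alpha$-th term $\gamma$ acts as $\exp(\theta_T)$ times a root of unity, which is non-trivial for $\alpha\ne0$. Hence $y=y_0$ and $\theta_Ty=0$, as claimed.

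\smallskip
{\it Exterior products.} Put $s_k(R)=\max_\xi(\lambda_1+\dots+\lambda_k)$ and $s_0=0$. By assumption $s_1$ is unbounded. Let $k$ be maximal such that $s_k-s_{k-1}$ is unbounded, and restrict $R$ to a sequence along which it tends to infinity. For local sections $y_1,\dots,y_k$ of $\Lambda_R$ consider
\[
y=p^{\lfloor s_k\rfloor}\,y_1\wedge\dots\wedge y_k .
\]
There are integers $N_R\to\infty$ with the following properties.
\begin{itemize}
\item[(i)] Always $\nu_0(y)\ge-1$, and $\nu_0(y)\le1$ for some $\xi$ and some germs $y_i$.
\item[(ii)] Changing the $y_i$ by sections of $\Lambda_0$ changes $y$ by a section with $\nu_0\ge N_R$.
\item[(iii)] At each $\xi$, the vector $y$ differs from an element of $H_k\otimes C_\xi$ by a vector with $\nu_0\ge N_R$.
\end{itemize}
Properties (i) and (ii) follow from the definition of $s_k$ and $s_{k-1}$. For (iii) with $k_\xi\le k$, write $y_i=y_i'+z_i$ with $y_i'\in S_\xi$ and $\nu_0(z_i)\ge-O(1)$. Then $\bigwedge y_i-\bigwedge y'_i$ has norm at least $-s_{k-1}-O(1)$, and $\bigwedge y_i'$ lies in $H_k\otimes C_\xi$ by the claim (it is zero if $k_\xi<k$). If $k_\xi>k$, then by maximality of $k$
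\[
\nu_{0,\xi}(y_1\wedge\dots\wedge y_k)\ge-s_{k+1}+\lambda_{k+1}(R,\xi)\ge-s_k-O(1)+\lambda_{k+1}(R,\xi),
\]
and the last term tends to infinity.

\smallskip
{\it The contradiction.} In characteristic zero, tensor products of semistable logarithmic Higgs bundles on a curve are semistable, see \cite{BP}. So $\bigwedge^k\gr E$ is semistable of degree zero, and all subbundles of $H_k$ have degree at most zero. The same then holds for $H_k^{\otimes m}$. Fix $m$ with $kma>1$. By the choice of $L$, the bundle $(H_k^{\otimes m})^*\otimes L$ on $X$ is generated by global sections $\ell_1,\dots,\ell_h$.

On each chart extend the $\ell_i$ to linear forms on $(\bigwedge^kW)^{\otimes m}$, and evaluate them on tensor products of $m$ elements $y$ as above. By (i)--(iii) and lemma \ref{basic}\,{\bf a}, modulo $p^{N_R-O(1)}$ the result depends neither on the chart nor on the representatives $y_i$ modulo $\Lambda_0$. We obtain maps
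\[
(\Lambda_R/\Lambda_0)^{\otimes km}\longrightarrow L\otimes\big(\hO/p^{N_R-O(1)}\Oh^+\big).
\]
The source is $kma$-positive. The target is $kma$-negative by lemma \ref{basic}\,{\bf a} and {\bf c}. So all these maps vanish. But for $y$ as in the second half of (i), some $\ell_i(y^{\otimes m})$ has valuation $O(1)$ at $\xi$, by (iii). This is impossible for large $R$.
\end{proof}

\section{Periodicity under Frobenius}

We first make some choices that do not depend on a metric. With $b$ as in proposition \ref{global}, fix $m$ such that
\[
\delta:=b\,v(\pi_m)\le1/100,
\]
and then $i\ge m$ with $p^iv(\pi_m)\ge p^2$. Choose a regular semistable model $f:\eZ\to\eX$ over a finite extension $K'$ of $K$, whose function field contains the rings $A_{j_0+i}$ of all charts. We take $K'$ so large that it contains $p^{1/4}$ and has a uniformizer $\varpi$ with $v(\varpi)\le1/100$. Let $\eZ_k$ be the special fibre, and write $L$ also for $f^*L$.

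\begin{lemma}\label{finite}
Up to isomorphism there are only finitely many vector bundles $M$ of rank $r$ on $\eZ\otimes\eo_{K'}/p^{1/2}$ whose restriction $M_k$ to $\eZ_k$ has total degree zero and satisfies $H^0(M_k\otimes L^{-1})=0$.
\end{lemma}

\begin{proof}
On the normalization of each component, $M_k\otimes L^{-1}$ has no section vanishing at the nodes. By Riemann--Roch, the maximal slopes of the restrictions of $M_k$ are bounded above. Since the total degree is zero, their degrees are bounded below. Over a finite field this leaves finitely many restrictions. The sets of gluing data at the nodes, and the groups $H^1(\eZ_k,\mathcal End\,M_k)$ which govern the successive liftings, are finite as well.
\end{proof}

Let $h$ be the number of these bundles and $n_1=\max(2,N_0)$. By theorem \ref{neg} we can now choose a metric $\nu$ such that $\Vh/\Lambda(\nu)$ is $p^{-n_1-h}$-negative.

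For the rest of this section sheaves live on $\eZ^+$, or by direct image on $\eZ$. Let $\Lambda\subset\Vh$ be the subsheaf of sections which lie in $\pi_N^{-b}w\Oh^+$ for all $N\ge N_0$ and all bases $w$ of level $N$ for $\nu$, wherever these are defined. Membership in $\Lambda$ can be tested at the generic points of $\eZ^+$. For every such $w$ we have
\begin{equation}\label{sand}
w\Oh^+\subset\Lambda\subset\pi_N^{-b}w\Oh^+,
\end{equation}
and $f_*\Lambda=\Lambda(\nu)$. We claim that
\begin{equation}\label{negZ}
\Hom(L^a,\Vh/\Lambda)=0\qquad\text{for }a\ge p^{-n_1-h}.
\end{equation}
On an affinoid perfectoid space $H^1(\Oh^+)$ is almost zero (\cite{Sch1}, Theorem 6.3). So by (\ref{sand}), $R^1f_*\Lambda$ is killed by $p^{\delta'}$ for every $\delta'>0$. Given a map as in (\ref{negZ}), its multiple by $p^{\delta'}$ therefore comes from a map $L^a\to\Vh/\Lambda(\nu)$ on $\eX^+$, and is zero. Since $\Vh/\Lambda$ is separated, (\ref{negZ}) follows.

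For $q=p^n$ let $\phi_q:\Oh^+/p^{c/q}\to\Oh^+/p^c$, with $c\le1$, be the isomorphism $y\mapsto y^q$.

\begin{prop}\label{models}
Let $n_1\le n\le n_1+h$ and $q=p^n$. There are a locally free $\Oh^+$-module $\Eh_n$ with $p^{\delta/q}\Lambda\subset\Eh_n\subset\Lambda$, and a bundle $M_n$ as in lemma \ref{finite}, such that
\[
\phi_q^*(\Eh_n/p^{1/2q})\cong M_n\otimes\Oh^+ .
\]
\end{prop}

\begin{proof}
Consider the sheaf of rings
\[
\Bh=\{y\in\Oh^+:y^q\in\Oh_\eZ+p\Oh^+\}
\]
on $\eZ_k$. The map $\phi_q$ identifies $\Bh/p^{1/q}\Oh^+$ with $\Oh_\eZ/p$. By faithful flatness, if $u\in\eo_{K'}$ divides $p$, then
\begin{equation}\label{flat}
\Bh\cap u^{1/q}\Oh^+=u^{1/q}\Bh+p^{1/q}\Oh^+.
\end{equation}
Let $\beta\in\Bh$ be a $q$-th root of $\pi_m^b$. We use bases $w$ of level $n+m$, so that $w\Oh^+\subset\Lambda\subset\beta^{-1}w\Oh^+$.

\smallskip
{\it Transition matrices.} If $w'=wy$ is another such basis, then $\beta y$ is integral. Let $g\in G$ fix the function field of $\eZ$. By proposition \ref{global}\,{\bf b} and the choice of $i$, we have $\beta\,g(y)\equiv\beta y$ modulo $p^{p^2/q}$. Raising to the $q$-th power, we see that the $q$-th powers of the entries of $\beta y$ are invariant modulo $p^3$. By lemma \ref{basic}\,{\bf d}, the entries of $\beta y$ lie in $\Bh$.

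\smallskip
{\it Gluing.} Set
\[
\Mh=(\Lambda\cap\beta^{-1}w\Bh)+p^{3/4q}\Lambda .
\]
This does not depend on $w$. Indeed, an element of $\Lambda\cap\beta^{-1}w'\Bh$ lies in $\beta^{-2}w\Bh$ and in $\beta^{-1}w\Oh^+$. By (\ref{flat}) it lies in $\beta^{-1}w\Bh+p^{3/4q}\Lambda$.

Let $P\subset\Oh_\eZ^r$ be the submodule of vectors $z$ such that $\beta^{-1}w\,z^{1/q}\in\Lambda$, where roots are taken entry by entry. It contains $\beta^q\Oh^r_\eZ$ and is defined by conditions at the generic points of $\eZ_k$. So it is reflexive, and hence locally free on the regular surface $\eZ$. If the columns of $\kappa$ are a local basis of $P$, put $e=\beta^{-1}w\,\kappa^{1/q}$. Since $\beta^q\kappa^{-1}$ is integral, we have $w\Oh^+\subset e\Oh^+\subset\Lambda$. By construction,
\[
\Mh=e\Bh+p^{3/4q}\Lambda\subset e\Bh+p^{1/2q}e\Oh^+ .
\]
So the transition matrices between the various bases $e$, and their inverses, have entries in $\Bh+p^{1/2q}\Oh^+$. Hence the modules $e\Oh^+$ glue to a module $\Eh_n$, and $\phi_q$ turns the transition matrices into those of a bundle $M_n$ on $\eZ\otimes\eo_{K'}/p^{1/2}$.

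\smallskip
{\it Sections.} A section of $M_{n,k}\otimes L^{-1}$ is represented locally by elements $y\in e\Bh$, after trivializing $L^{1/q}$ by roots of local generators of $L$. The elements $\varpi^{-1/q}y$ define a map $L^{1/q}\to\Vh/\Lambda$, which is zero by (\ref{negZ}). So $y$ lies in $\varpi^{1/q}\Lambda\cap\beta^{-1}w\Bh$. Now (\ref{flat}) shows that $\varpi^{-1/q}y\in\Mh\subset e\Oh^+$. Thus the section is zero.

\smallskip
{\it Degree.} The line bundle $\det\Eh_n$ is a lattice in $\det E\otimes\hO$. It differs from a line bundle on $\eZ$ extending $\det E$ by a Cartier divisor supported on the special fibre, and this divisor is defined on a finite cover $\eZ'$ of $\eZ$. So $\det\Eh_n$ comes from a line bundle on $\eZ'$ of generic degree zero, which then has total degree zero on the special fibre. For $\eZ'$ large enough, its $q$-th power agrees with $\det M_n$ on the reduced special fibre. Since $\eZ'\to\eZ$ is finite and flat, $\deg M_{n,k}=0$.
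\end{proof}

The next lemma is a variant of the passage from Frobenius modules to \'etale coverings used in \cite{LS}. It allows a small cokernel.

\begin{lemma}\label{frob}
Let $\Wh$ be a locally free $\Oh^+/p^{1/2}$-module of rank $r$. Let $\Phi$ be the $Q$-th power Frobenius, where $Q>1$ is a power of $p$. Suppose that there is a map $\Psi:\Wh\to\Phi^*\Wh$ whose cokernel is killed by $p^d$, with $0<d<1/6$. Then $\Wh/p^{1/2-2d}$ has $r$ global sections whose span contains $p^d\Wh$.
\end{lemma}

\begin{proof}
Let $O$ be the local ring of $\eZ^+$ at a point of the special fibre. It is henselian, and it is normal with algebraically closed fraction field. So all finite \'etale covers of $O[1/p]$ split. The same then holds for its completion and for the tilt $O^\flat[1/p^\flat]$, by \cite{Sch1}, Proposition 7.4 and Theorem 7.9. We identify $O^\flat/p^\flat$ with $O/p$ and write $p$ for $p^\flat$.

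Lift the matrix of $\Psi$ to a matrix $J$ over $O^\flat$. Then $p^dJ^{-1}$ is integral. Write $y^{[Q]}$ for the entrywise $Q$-th power. The equation $y^{[Q]}=Jy$ defines a finite \'etale scheme of $r$-dimensional $\F_Q$-vector spaces over $O^\flat[1/p]$. So there is an invertible matrix $Y$ with $Y^{[Q]}=JY$. Taking valuations at the generic points in this equation and in $(Y^{-1})^{[Q]}=Y^{-1}J^{-1}$, we see that $Y$ and $p^dY^{-1}$ are integral. Hence, near the given point, $\Wh$ has sections $y_1,\dots,y_r$ with $\Psi y_i=\Phi^*y_i$ whose span contains $p^d\Wh$.

Now take two such systems near some point, and lift them to matrices $Y,Y'$ over $O^\flat$. Then $Y^{[Q]}=JY(1+p^{1/2-2d}N)$ with $N$ integral, and similarly for $Y'$. So $Z=Y^{-1}Y'$ satisfies
\[
Z^{[Q]}=(1+p^{1/2-2d}N)^{-1}\,Z\,(1+p^{1/2-2d}N').
\]
It follows that $Z$ is integral and $Z^{[Q]}\equiv Z$ modulo $p^{1/2-2d}$. As $O^\flat$ is local, $Z$ is congruent to a matrix over $\F_Q$. The same holds for $Z^{-1}$.

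Thus, modulo $p^{1/2-2d}$, our local systems of sections form a $\GL_r(\F_Q)$-torsor on the special fibre of $\eZ^+$. It descends to the special fibre of a finite cover of $\eZ$ and lifts to a finite \'etale cover of that model. Therefore it is trivial on $\eZ^+$.
\end{proof}

\begin{theorem}\label{trivial}
If $(\gr E,\theta)$ is semistable of degree zero, then $\MM_{\Fil}$ is a free $\BB^+$-module on $\tX$.
\end{theorem}

\begin{proof}
By lemma \ref{finite} there are $n<n'$ between $n_1$ and $n_1+h$ with $M_n\cong M_{n'}$. Put $q=p^n$, $Q=p^{n'-n}$ and $\Wh=\phi_q^*(\Eh_{n'}/p^{1/2q})$. Then
\[
\Phi^*\Wh\cong M_{n'}\otimes\Oh^+\cong M_n\otimes\Oh^+\cong\phi_q^*(\Eh_n/p^{1/2q}).
\]
Multiplication by $p^{\delta/q}$ maps $\Eh_{n'}$ into $\Eh_n$, and also $\Eh_n$ into $\Eh_{n'}$. So it induces a map $\Wh\to\Phi^*\Wh$ as in lemma \ref{frob}, with $d=2\delta$.

We obtain $r$ global sections of $\Eh_{n'}/p^{(1/2-2d)/q}$ whose span contains $p^{d/q}\Eh_{n'}$. Their local lifts are bases of a lattice $\Eh\subset\Vh$, and they trivialize $\Eh/p^c$ for $c=(1/2-3d)/q>0$. Since $H^1(\Oh^+/p^c)=0$, this trivialization lifts to all $\Eh/p^{lc}$ and so to $\Eh$. Hence $\Vh$ is trivial. By (\ref{coh}), a basis of $\Vh$ lifts to all $\MM_{\Fil}/t^l$, and so to $\MM_{\Fil}$.
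\end{proof}

\section{Connections and their representations}

We return to the original field $K$ and fix $x\in U(K)$. Put $\Pi=\pi_1(U,\ox)$, and let $\overline\Pi$ be the geometric fundamental group. The point $x$ splits the projection $\Pi\to G_K$.

A \emph{$B$-representation} of $\Pi$ is a finite-dimensional $B$-vector space with a semilinear action. We require that its matrices in some basis have entries in $t^{-l}B^+$ for some $l$ and are continuous for the canonical topology. It then has a stable $B^+$-lattice. We call it \emph{de Rham} if it has a basis fixed by $x_*G_K$. Together with such a basis, it is the same as a continuous $G_K$-equivariant homomorphism $\overline\Pi\to\GL_r(B)$.

Let $\eC_{X,D}$ be the category of logarithmic connections of degree zero all of whose subconnections have degree at most zero. The degree of a logarithmic connection is minus the sum of the traces of its residues. So $\eC_{X,D}$ contains all connections with nilpotent residues, and for $D=\emptyset$ it is the category of \emph{all} connections.

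Every $E$ in $\eC_{X,D}$ has a Griffiths transverse filtration for which $(\gr E,\theta)$ is semistable. This is due to Simpson \cite{Si}, Theorem 2.5, for $D=\emptyset$ and to Langer \cite{La}, Theorem 5.5, in general. Langer's filtration is canonical, hence defined over $K$. With \cite{BP} it follows that $\eC_{X,D}$ is closed under tensor products. We define
\[
\rho(E)=H^0(\tX,\MM(E)[1/t]).
\]
This space carries a semilinear action of $G$. Its definition involves neither a filtration nor a model.

\begin{theorem}\label{main}
{\bf a} For $E$ in $\eC_{X,D}$, the action of $G$ on $\rho(E)$ factors through $\Pi$ and makes $\rho(E)$ a de Rham $B$-representation. There is a natural $G_K$-equivariant isomorphism $\rho(E)=E_x\otimes_KB$. The functor $\rho$ is exact and commutes with tensor products, duals and pullback along finite maps of curves.\\
{\bf b} An element $g$ of an inertia group above $y\in D(\oK)$ acts on $\rho(E)\cong E_y\otimes_{\oK}B$ by $\exp(c(g)\,t\,\mathrm{Res}_y\nabla)$, where $c$ is the Kummer character of a local parameter.\\
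{\bf c} The functor $\rho$ is fully faithful, and $\Hom_{\overline\Pi}(\rho(E),\rho(E'))=\Hom_\nabla(E,E')\otimes_KB$.\\
{\bf d} For $D=\emptyset$, the functor $\rho$ is an equivalence from the category of all vector bundles with connection on $X$ to the category of de Rham $B$-representations of $\pi_1(X,\ox)$. In particular, {\rm(\ref{bij})} is a bijection.
\end{theorem}

\begin{proof}
{\bf a} and {\bf b} Choose a filtration as above. By theorem \ref{trivial} and (\ref{coh}), $V^+=H^0(\tX,\MM_{\Fil})$ is a $G$-stable free $B^+$-module of rank $r$ with $V^+\otimes\BB^+=\MM_{\Fil}$. Hence
\begin{equation}\label{comp}
\rho(E)\otimes_{B^+}\BB^+=\MM(E)[1/t].
\end{equation}
Express a basis of $V^+$ in a local basis of $\MM_{\Fil}$ over a chart. Formula (\ref{actM}) and the continuity of the action of $G$ on sections of $\BB^+/t^l$ show that $G$ acts continuously on $V^+$.

Let $\widetilde y$ be a point of $\tX$ above $y\in X(\oK)$. Evaluation of (\ref{comp}) at $\widetilde y$ identifies $\rho(E)$ with the pullback of $E$ along $s_{\widetilde y}:\Oh_X\to B^+$, with $t$ inverted. If $y\in U$, then Taylor's formula identifies this pullback with the one along $\Oh_X\to\oK\subset B^+$, which is $E_y\otimes B$. This identification is canonical, so it is equivariant for the stabilizer of $\widetilde y$. Thus the inertia groups above $U$ act trivially, the action factors through $\Pi$, and $\rho(E)=E_x\otimes B$. The remaining assertions of {\bf a} follow from this and the corresponding properties of $\MM$. If $y\in D$, then $s_{\widetilde y}(T)=0$, and (\ref{actM}) gives {\bf b}.

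{\bf c} Using internal homs, it suffices to compute invariants. A $G_K$-stable subspace of $E_x\otimes B$ is spanned by $G_K$-invariant vectors, and this applies to $\rho(E)^{\overline\Pi}$. So we must show that each $G$-invariant section $y\ne0$ of $\MM[1/t]$ comes from a horizontal section of $E$. We may enlarge $K$ and use the charts of section 3.

For $i\ne0$, the module $C_\xi(i)$ has no invariants under the group fixing $F(T^{1/p^\infty})$. This follows from (\ref{dec}), since $\chi(\sigma)^i\sigma-1$ has a continuous inverse on $\widehat K^\circ_\infty$ (\cite{Ta}, \S\,3.1, Proposition 7). Looking at the leading term of $y$ in the $t$-adic filtration, we conclude that $y\in\MM$. Its image $\overline y$ in $E\otimes\hO$ is $G$-invariant. By lemma \ref{basic}\,{\bf d} and formal GAGA, it lies in $H^0(X,E)$.

On a chart, $y-s^*\overline y$ lies in $t\MM$ and is invariant under the group fixing the roots of $T$. By the same vanishing it is zero. Finally, invariance of $s^*\overline y$ under $G$ gives $\nabla\overline y=0$ by (\ref{actM}).

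{\bf d} Let $V$ be a de Rham $B$-representation and $V^+$ a stable lattice. Descent of $V^+\otimes\BB^+_{\dR}$ along the universal pro-finite \'etale cover gives a locally free $\BB^+_{\dR}$-module $\mathbb W$ on the pro-\'etale site of $X$.

We use the extension by Gao, Min and Wang of the functor of Liu and Zhu (\cite{GMW}, Theorem 9.7, applied modulo all powers of $t$). It attaches to any such $\mathbb W$ a $G_K$-equivariant vector bundle $\Eh^+$ on $X\widehat\otimes B^+$, an equivariant connection on $\Eh=\Eh^+[1/t]$, and an equivariant horizontal isomorphism
\begin{equation}\label{gmw}
\mathbb W\otimes\Oh\BB_{\dR}\cong\Eh\otimes\Oh\BB_{\dR}.
\end{equation}
By GAGA modulo $t^l$ and Grothendieck's existence theorem, $\Eh$ is an algebraic bundle with connection on $X\otimes_KB$. Evaluating (\ref{gmw}) above $x$ gives $\Eh_x\cong V$ as $G_K$-modules. So $\Eh_x$ has an invariant basis.

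Let $z$ be a local parameter at $x$. The connection trivializes $\Eh$ on the formal neighbourhood of $x$. For each $n$ and for large $l$, Taylor expansion therefore gives an equivariant embedding
\[
H^0(\Eh(nx))\hookrightarrow\Eh_x\otimes_K\big(z^{-n}K[z]/z^lK[z]\big).
\]
The target has an invariant basis, hence so does the source. The invariants for varying $n$ form a graded module over $\bigoplus_nH^0(X,\Oh(nx))$. It defines a bundle $E$ on $X$ with $E\otimes_KB=\Eh$. The connection is equivariant, so it descends to $E$.

Taking horizontal sections in (\ref{gmw}) and pulling back to $\tX$, we get an equivariant isomorphism $V\otimes\BB^+\cong\MM(E)[1/t]$. Its global sections give $V\cong\rho(E)$.
\end{proof}

We can now answer the questions of Deninger and Werner recalled in the introduction.

\begin{cor}\label{cons}
Let $D=\emptyset$.\\
{\bf a} A vector bundle on $X$ underlies the connection attached to some de Rham $B$-representation if and only if all its indecomposable summands over $\oK$ have degree zero.\\
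{\bf b} If $E$ is semistable as a vector bundle, then $\overline\Pi$ preserves $E_x\otimes B^+$, and its action modulo $t$ does not depend on $\nabla$. If $E_{\C_p}$ lies in the category $\mathfrak B_{X_{\C_p}}$ of \cite{DW1}, this action is the representation constructed there.\\
{\bf c} If $g:Y\to X$ is smooth and projective, then the Gauss--Manin connection satisfies $\rho(H^i_{\dR}(Y/X))\cong(R^ig_*\Q_p)_{\ox}\otimes B$.\\
{\bf d} The Zariski closure of the image of $\overline\Pi$ in $\GL(E_x\otimes B)$ is the base change to $B$ of the differential Galois group of $(E,\nabla)$ at $x$.
\end{cor}

\begin{proof}
{\bf a} Combine theorem \ref{main}\,{\bf d} with the criterion of Weil and Atiyah for the existence of a connection \cite{We}, \cite{At}.

{\bf b} Use the trivial filtration. Then $V^+=E_x\otimes B^+$ and $V^+/t=H^0(\tX,E\otimes\hO)$. In \cite{DW1}, \S\,6, the representation modulo $p^n$ is the Galois action on the sections of a model of $E$ modulo $p^n$, over a covering which trivializes it. By lemma \ref{basic}\,{\bf c}, pullback to $\tX$ is an isomorphism on these sections. It commutes with the action and with evaluation above $x$. Now pass to the limit. This description of their functor is also found in \cite{Wu}.

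{\bf c} By the relative comparison theorem (\cite{Sch2}, Theorem 8.8), $\MM(H^i_{\dR}(Y/X))[1/t]$ is isomorphic to $R^ig_*\Q_p\otimes\BB^+[1/t]$. Take sections over $\tX$.

{\bf d} Since $\rho$ is a tensor functor, the closure is contained in the differential Galois group. It is $G_K$-stable, hence defined over $K$. By Chevalley's theorem it is the stabilizer of a $K$-rational line in a tensor construction on $E_x$. This line spans a de Rham subrepresentation, which comes from a subconnection by theorem \ref{main}\,{\bf d}. So the differential Galois group stabilizes the line.
\end{proof}

Finally we remove the semistability condition on open curves. Fix a $G_K$-invariant $\Q$-linear retraction $\Re:\oK\to\Q$, which plays the role of the real part.

\begin{cor}\label{regular}
There is an exact and fully faithful tensor functor from the category of all connections on $U$ with regular singularities to the category of de Rham $B$-representations of $\Pi$. On connections with rational exponents it does not depend on $\Re$, and their local monodromy is quasi-unipotent.
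\end{cor}

\begin{proof}
Choose a finite Galois cover $Y\to X$ whose ramification above $D$ makes $\Re$ of all exponents integral. The pullback of the connection has a unique logarithmic extension $E_Y$ with exponents in $\ker\Re$, by Deligne \cite{De}, II.5. This extension is Galois equivariant. Its formation is exact and commutes with tensor products and with enlarging $Y$.

The degree of any subconnection of $E_Y$ lies in $\Z\cap\ker\Re=0$, so theorem \ref{main} applies on $Y$. The group $G$ acts on $\rho(E_Y)$. Over $U$ the sheaf $\MM(E_Y)$ is the one attached to the given connection. So the proof of theorem \ref{main}\,{\bf a} shows that $\rho(E_Y)$ is a de Rham $B$-representation of $\Pi$.

Horizontal sections over the preimage of $U$ extend to $E_Y$, because no exponent is a non-zero integer. Full faithfulness now follows from theorem \ref{main}\,{\bf c} and Galois descent. For rational exponents, $E_Y$ is the extension with nilpotent residues, and theorem \ref{main}\,{\bf b} gives the last assertion.
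\end{proof}

\section{Open questions}

{\bf a} Does theorem \ref{main} hold for smooth projective varieties of any dimension? Our proof does not show this. Propositions \ref{global} and \ref{models} use that reflexive modules on a regular surface are locally free. In higher dimension the vanishing of the Chern classes would have to replace that fact.

\medskip\noindent
{\bf b} For $D\neq\emptyset$, does every de Rham $B$-representation whose local monodromy has eigenvalues congruent to $1$ modulo $t$ come from $\eC_{X,D}$? The proof of theorem \ref{main}\,{\bf d} suggests that the missing ingredient is a logarithmic version of (\ref{gmw}).

\medskip\noindent
{\bf c} Can one recognize on the de Rham side those connections for which $\rho(E)$ is defined over $\overline\Q_p$? By corollary \ref{cons}\,{\bf c} they include all Gauss--Manin connections.

\end{document}
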